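# A local Le Calvez–Yoccoz theorem in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** An irrationally elliptic fixed point of an area-preserving surface map is never isolated as an invariant set. Çineli, Ginzburg, Gürel and Mazzucchelli asked whether this local result extends to higher dimensions. We prove that it does for every non-resonant elliptic fixed point of a $C^1$ symplectic map, and more generally when there is no sum resonance. Every neighbourhood of such a point contains another periodic orbit or a non-trivial invariant continuum through the point. No twist, Diophantine or global hypothesis is needed. An example in dimension four shows that non-degeneracy of all iterates is not enough. The proof combines an energy barrier that is uniform in the period with a finite-dimensional degree argument.

## 1. Introduction

Let $\varphi$ be a local diffeomorphism fixing a point $x$. For a neighbourhood $N$ of $x$, let $\operatorname{Inv}(N)$ be the set of points whose full orbit is defined and lies in $N$. The point $x$ is *locally maximal*, or *isolated as an invariant set*, if $\operatorname{Inv}(N)=\{x\}$ for some $N$. Hyperbolic fixed points are locally maximal. By a *hedgehog at $x$* we mean a compact connected set $K$ with $\varphi(K)=K$ and $\{x\}\subsetneq K$.

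### Previous results

In dimension two, an irrationally elliptic fixed point of an area-preserving map is never locally maximal. This follows from the index theorem of Le Calvez and Yoccoz [LCY] and from Franks' proof of it [Fr]; see [CGGM, Appendix]. Hedgehogs of holomorphic germs in one variable were constructed by Pérez-Marco [PM]. There are holomorphic extensions with a single neutral direction [FLRT].

For symplectic maps in higher dimensions, the known results are of two kinds.

* KAM theory and the Birkhoff–Lewis theorem give invariant tori or periodic orbits near an elliptic point. They need more smoothness, together with twist or arithmetic conditions.
* Floer theory gives results under global hypotheses. Ginzburg and Gürel [GG2] proved that no fixed point of a Hamiltonian pseudo-rotation of $\mathbb{CP}^n$ is locally maximal. Çineli, Ginzburg, Gürel and Mazzucchelli [CGGM] proved the same for closed orbits of non-degenerate, dynamically convex Reeb flows on $S^{2n-1}$ with finitely many simple closed orbits.

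The more recent extensions of the Le Calvez–Yoccoz theorem in [CP] and [HL] mainly concern surfaces and three-manifolds.

After recalling the two-dimensional theorem, the authors of [CGGM, §1.2] write that "nothing like this local result is known in higher dimensions". They raise the question for elliptic fixed points all of whose iterates are non-degenerate. I know of no later answer.

### New results

Identify $\mathbb R^{2n}$ with $\mathbb C^n$ by $(q,p)\mapsto q+ip$, with symplectic form $\sum dq_\nu\wedge dp_\nu$. For $\theta\in\mathbb R^n$ put
$$R_\theta=\operatorname{diag}(e^{2\pi i\theta_1},\dots,e^{2\pi i\theta_n}).$$
We say that $\theta$ has *no sum resonance* if
$$m\cdot\theta\notin\mathbb Z\qquad\text{for all } m\in\mathbb Z_{\ge0}^n\setminus\{0\}.\tag{$\star$}$$
This holds when $\theta$ is *non-resonant*, that is, when $1,\theta_1,\dots,\theta_n$ are rationally independent. It also allows many resonances, for example $\theta_1=\dots=\theta_n\notin\mathbb Q$.

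**Theorem A.** *Let $\varphi$ be a $C^1$ local symplectic diffeomorphism fixing $x$. Suppose $d\varphi(x)$ is symplectically conjugate to $R_\theta$, where $\theta$ satisfies $(\star)$. Then every neighbourhood of $x$ contains a periodic orbit other than $\{x\}$, or a hedgehog at $x$. In particular, $x$ is not locally maximal.*

Hyperbolic directions may be added. Let $E^c$ be the sum of the generalized eigenspaces of $d\varphi(x)$ for eigenvalues of modulus one. It is a symplectic subspace.

**Theorem B.** *Let $\varphi$ be a $C^2$ local symplectic diffeomorphism fixing $x$. Suppose $E^c\neq0$ and $d\varphi(x)|_{E^c}$ is symplectically conjugate to $R_\theta$, where $\theta$ satisfies $(\star)$. Then the conclusion of Theorem A holds.*

Thus a fixed point whose elliptic part, if any, is non-resonant is *locally maximal if and only if it is hyperbolic*.

**Corollary C.** *Let $c$ be a closed orbit of a smooth Hamiltonian flow on a regular energy level, for instance a Reeb or geodesic flow. Suppose its linearized return map satisfies the hypothesis of Theorem B. Then every neighbourhood of $c$ in the energy level contains another closed orbit, or a compact connected invariant set strictly containing $c$.*

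Neither the resonance hypothesis nor the symplectic hypothesis can be dropped.

**Proposition D.**

1. *For every $\theta\in\mathbb R$ there is a real-analytic symplectic germ of $(\mathbb R^4,0)$ whose linear part is symplectically conjugate to $R_{(\theta,-\theta)}$ and for which $0$ is locally maximal.*
2. *For every $\theta\in\mathbb R^2$ there is a real-analytic volume-preserving germ of $(\mathbb R^4,0)$ with linear part $R_\theta$ for which $0$ is locally maximal.*

For irrational $\theta$, the fixed point in (1) is elliptic and all its iterates are non-degenerate. So the literal extension of the surface theorem is false, while the extension to non-resonant points is true in every dimension. Part (2) shows that volume preservation, which suffices on surfaces, does not suffice in higher dimensions.

I do not decide the question for every sum-resonant vector; $(2\theta,-\theta)$ is an example left open. Also, unlike Pérez-Marco's hedgehogs, ours are not shown to reach the boundary of the given neighbourhood.

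### Method and credit

The organizing idea is the barrier principle of Groman [Gr, §§3–4]. An energy barrier that depends only on isolation and low-order bounds stays uniform along a degenerating family. A local Floer class therefore survives in an action window of fixed width. In [Gr] the degenerating parameter is a smoothing scale. Here it is the period $k$, chosen so that $d\varphi^k(x)\to\mathrm{id}$.

Barriers uniform in the period are due to Ginzburg and Gürel [GG1, GG2], and to Allais [Al] for generating functions. We prove the version we need by taking Hausdorff limits, in the spirit of [CP].

The new step is to use two barriers against each other. An outer barrier $\varepsilon$ gives the compactness needed to multiply $r$ copies of the local class. Long non-zero products of this kind appear in Çineli's work [Çi]. We deform the product at total cost $\varepsilon$, by a discrete version of Gromov's inhomogeneous Cauchy–Riemann argument. This forces a fixed fraction of the $r$ factors away from $x$. If there were no hedgehog, an inner barrier would charge each of them a fixed energy, which is impossible for large $r$.

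Everything is carried out with Chaperon's discrete action [Ch]. No Floer theory is assumed.

## 2. The discrete action

Write $\{t\}=t-\lfloor t\rfloor$.

**Lemma 1.** *If $\theta$ satisfies $(\star)$, then for every $\delta\in(0,1)$ there is $k\geq1$ with $0<\{k\theta_\nu\}<\delta$ for all $\nu$.*

*Proof.* Let $\Gamma=\{m\in\mathbb Z^n: m\cdot\theta\in\mathbb Z\}$ and let $V$ be its real span. The cone $V\cap\mathbb R^n_{\ge0}$ is rational polyhedral. If it were non-zero, it would contain a non-zero rational vector, and a positive multiple of that vector would lie in $\Gamma$. This contradicts $(\star)$.

Hence $V$ misses the standard simplex. By separation there is $\xi\perp V$ with all $\xi_\nu>0$. By Kronecker's theorem, the closure of the set of $k\theta$, $k\ge1$, in $\mathbb R^n/\mathbb Z^n$ consists of all $t$ with $m\cdot t\in\mathbb Z$ for every $m\in\Gamma$. It therefore contains $s\xi$ for all real $s$. For small $s>0$ this point lies in the open box $(0,\delta)^n$. ∎

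### Reduction to small angles

It suffices to prove Theorem A for an iterate $\varphi^\ell$. Indeed, if $K$ is a hedgehog or a non-trivial periodic orbit of $\varphi^\ell$ close to $x$, then $\bigcup_{0\le j<\ell}\varphi^j(K)$ is one for $\varphi$, also close to $x$. The vector $\ell\theta$ again satisfies $(\star)$.

By Lemma 1 and Darboux's theorem we may therefore assume
$$x=0\in\mathbb R^{2n},\qquad d\varphi(0)=R_\theta,\qquad 0<\theta_\nu<\tfrac14 .$$
Each $\theta_\nu$ is irrational by $(\star)$. Put $\vartheta_\nu=2\pi\theta_\nu$.

### A generating function

Write $\varphi(q,p)=(q',p')$ and $y=p'$. The matrix $\partial p'/\partial p(0)=\operatorname{diag}(\cos\vartheta_\nu)$ is invertible, so $(q,y)$ are $C^1$ coordinates near $0$. In these coordinates the form $p\,dq+q'\,dy$ has $C^1$ coefficients, and it is closed because $\varphi$ is symplectic. So it equals $dS$ for a $C^2$ function $S(q,y)$ with $S(0)=0$ and $dS(0)=0$. The quadratic part of $S$ is
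$$S_0(q,y)=\sum_\nu\Big(q_\nu y_\nu\sec\vartheta_\nu-\tfrac12(q_\nu^2+y_\nu^2)\tan\vartheta_\nu\Big).$$

Replace $S$ by $S_0+\chi(\cdot/\delta)(S-S_0)$, where $\chi$ is a bump function equal to $1$ near $0$. This function is defined on all of $\mathbb R^{2n}$, and its Hessian converges uniformly to that of $S_0$ as $\delta\to0$. For small $\delta$, the maps
$$\alpha(q,y)=(q,\partial_qS(q,y)),\qquad \beta(q,y)=(\partial_yS(q,y),y)$$
are Lipschitz-small perturbations of linear isomorphisms. They are thus bi-Lipschitz homeomorphisms of $\mathbb R^{2n}$ fixing $0$.

Near $0$ we have $\varphi\circ\alpha=\beta$. So the homeomorphism
$$f=\alpha^{-1}\circ\beta$$
is topologically conjugate to $\varphi$ near $0$. It remains to prove the conclusion of Theorem A for $f$.

### The action

Let $\Lambda_k=(\mathbb R^{2n})^{\mathbb Z/k}$, with the Euclidean norm. For $z=(z_j)\in\Lambda_k$ with $z_j=(q_j,y_j)$, set
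$$\mathcal A_k(z)=\sum_{j\in\mathbb Z/k}\big(S(q_j,y_j)-y_j\cdot q_{j+1}\big).$$
Its partial derivatives are
$$\partial_{y_j}\mathcal A_k=\partial_yS(z_j)-q_{j+1},\qquad \partial_{q_{j+1}}\mathcal A_k=\partial_qS(z_{j+1})-y_j .$$
Hence $|\nabla\mathcal A_k(z)|^2=\sum_j|\alpha(z_{j+1})-\beta(z_j)|^2$. In particular, the critical points are exactly the sequences with $z_{j+1}=f(z_j)$ for all $j$.

With $C=\operatorname{Lip}(\alpha^{-1})$ and $L=1+\sup\|D^2S\|$, we have
$$|z_{j+1}-f(z_j)|\le C|\nabla\mathcal A_k(z)|,\qquad \|D^2\mathcal A_k\|\le L.\tag{1}$$
Both constants are independent of $k$. The gradient flow of $\mathcal A_k$ is complete and $C^1$.

The origin is a critical point with $\mathcal A_k(0)=0$. Let $Q_k$ be the quadratic part of $\mathcal A_k$ there, obtained by replacing $S$ with $S_0$. We also need the quadratic form
$$P_r(z)=\sum_{j\in\mathbb Z/r}y_j\cdot(q_j-q_{j+1})\qquad\text{on }\Lambda_r .$$

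**Lemma 2.**

1. *The form $Q_k$ is non-degenerate, and its negative index is $\iota_k=nk+n+2\sum_\nu\lfloor k\theta_\nu\rfloor$.*
2. *For $r\geq2$, the Hessian of $P_r$ has exactly $n(r-1)$ positive eigenvalues, counted with multiplicity. One of them is $2\sin(\pi/r)$.*

*Proof.* Both forms split over $\nu$, so take $n=1$. Let $\zeta=e^{2\pi il/k}$ with $-k/2<l\le k/2$. On complex sequences $z_j=\zeta^j(u,w)$, the Hessian of $Q_k$ acts by the matrix
$$\begin{pmatrix}-\tan\vartheta&\sec\vartheta-\bar\zeta\\ \sec\vartheta-\zeta&-\tan\vartheta\end{pmatrix}.$$
Its eigenvalues are $-\tan\vartheta\pm|\sec\vartheta-\zeta|$. The smaller one is negative. For the larger one, note that
$$|\sec\vartheta-\zeta|^2-\tan^2\vartheta=2\sec\vartheta\,\big(\cos\vartheta-\cos(2\pi l/k)\big).$$
This is non-zero because $\theta$ is irrational. It is negative exactly when $|l|<k\theta$, which holds for $1+2\lfloor k\theta\rfloor$ values of $l$. This proves (1).

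The form $P_r$ is the case $\vartheta=0$, $k=r$. Its eigenvalues are $\pm|1-\zeta|$ with $\zeta^r=1$, which proves (2). ∎

If $\{k\theta_\nu\}<1/r$, then $\lfloor rk\theta_\nu\rfloor=r\lfloor k\theta_\nu\rfloor$. Lemmas 1 and 2 therefore show that **for every $r\ge2$ there is $k\geq1$ such that**
$$r\,\iota_k=\iota_{kr}+n(r-1).\tag{2}$$

## 3. The energy barrier

Fix a compact neighbourhood $N$ of $0$. Let $K$ be the connected component of $0$ in the compact set $\operatorname{Inv}(N)=\bigcap_{j\in\mathbb Z}f^j(N)$. Then $K$ is compact and $f(K)=K$.

A *tail* is a curve $z:(-\infty,0]\to\Lambda_k$, for some $k$, which solves $\dot z=\nabla\mathcal A_k(z)$ or $\dot z=-\nabla\mathcal A_k(z)$ and tends to $0$ as $s\to-\infty$. Its *energy* and *trace* are
$$E=\int_{-\infty}^0|\dot z|^2ds=|\mathcal A_k(z(0))|,\qquad T=\{0\}\cup\{z_j(s): j\in\mathbb Z/k,\ s\le0\}.$$
The trace is a compact connected subset of $\mathbb R^{2n}$.

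**Lemma 3 (barrier).** *For every open set $U\supset K$ there is $\varepsilon(U)>0$, independent of $k$, such that every tail with trace in $N$ and energy at most $\varepsilon(U)$ has its trace in $U$.*

*Proof.* By (1), a tail satisfies $|\ddot z|\le L|\dot z|$. Hence $|\dot z(s-\tau)|\ge e^{-L\tau}|\dot z(s)|$ for $\tau\ge0$. Squaring and integrating in $\tau$ gives $|\dot z(s)|^2\le2LE$ for all $s\le0$. By (1) again,
$$|z_{j+1}(s)-f(z_j(s))|\le C\sqrt{2LE}\qquad\text{for all } j,s .$$
Since $j\mapsto j+1$ permutes $\mathbb Z/k$ and $f(0)=0$, the Hausdorff distance between $T$ and $f(T)$ is at most $C\sqrt{2LE}$.

Suppose the lemma fails. Then there are tails, of possibly different periods, with energies tending to $0$ and traces $T_m\subset N$ that meet $N\setminus U$. A subsequence of $T_m$ converges in the Hausdorff metric to a compact set $T_\infty\subset N$.

This limit is connected, contains $0$, and meets $N\setminus U$. By the estimate above, $f(T_\infty)=T_\infty$. So $T_\infty\subset K\subset U$, a contradiction. ∎

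For the rest of this section and in Section 4, assume:

> **(H)** $K\subset\operatorname{int}N$, and $\{0\}$ is the only periodic orbit of $f$ contained in $N$.

Fix the outer barrier $\varepsilon=\varepsilon(\operatorname{int}N)$.

Let $\Lambda_k=E_k^+\oplus E_k^-$ be the splitting into the positive and negative eigenspaces of $Q_k$. Let $W_k^\pm$ be the set of endpoints $z(0)$ of tails of $\pm\nabla\mathcal A_k$. Then
$$\pm\mathcal A_k>0\quad\text{on } W_k^\pm\setminus\{0\}.\tag{3}$$
Define
$$D_k^\pm=\{w\in W_k^\pm:|\mathcal A_k(w)|\le\varepsilon\}.$$

**Lemma 4.** *For every $k$ and either sign, the following hold.*

1. *Every tail ending in $D_k^\pm$ has its trace in $N$, and $D_k^\pm$ is compact.*
2. *There are an open set $O_k^\pm\supset D_k^\pm$ in $\Lambda_k$ and a $C^1$ map $\sigma_k^\pm:O_k^\pm\to E_k^\mp$ such that*
$$D_k^\pm\subset(\sigma_k^\pm)^{-1}(0)\subset W_k^\pm,\qquad \ker d\sigma_k^\pm(0)=E_k^\pm .$$

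*Proof.* Fix $k$ and the sign, and write $D,W$ for $D_k^\pm,W_k^\pm$. Let $\Phi^s$ be the flow of $\pm\nabla\mathcal A_k$.

(1) Let $w\in D$. For very negative $s$, the point $\Phi^s(w)$ lies in $(\operatorname{int}N)^k$. Suppose it first leaves this open set at a time $s_0\le0$. Then the tail ending at $\Phi^{s_0}(w)$ has energy at most $\varepsilon$, and its trace lies in $N$ but not in $\operatorname{int}N$. This contradicts Lemma 3. So $\Phi^s(w)\in N^k$ for all $s\le0$.

Conversely, suppose $\Phi^s(w)\in N^k$ for all $s\leq0$. The limit points of this bounded gradient trajectory as $s\to-\infty$ are critical points in $N^k$. By (H), the only such critical point is $0$. Hence $w\in W$. We conclude that
$$D=\{w:\ |\mathcal A_k(w)|\le\varepsilon,\ \ \Phi^s(w)\in N^k\text{ for all }s\le0\},$$
which is compact.

(2) By Lemma 2, the origin is a hyperbolic zero of the $C^1$ vector field $\pm\nabla\mathcal A_k$, with unstable space $E_k^\pm$. By the unstable manifold theorem, its local unstable manifold is a $C^1$ graph tangent to $E_k^\pm$. Thus there are open neighbourhoods $V'\subset V$ of $0$ and a $C^1$ map $\sigma_0:V\to E_k^\mp$ such that:

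* $d\sigma_0(0)$ is the orthogonal projection;
* $\sigma_0^{-1}(0)\subset W$;
* $\sigma_0$ vanishes at every point whose backward trajectory stays in $V'$.

The set $D$ is compact and backward invariant. On it, the functions $|\mathcal A_k\circ\Phi^{-t}|$ decrease pointwise to $0$ as $t\to\infty$. By Dini's theorem they converge uniformly. By (3), $|\mathcal A_k|$ is bounded away from zero on the compact set $D\setminus V'$. So there is $t_0$ with $\Phi^{-t}(D)\subset V'$ for all $t\ge t_0$.

Put $O_k^\pm=\Phi^{t_0}(V)$ and $\sigma_k^\pm=\sigma_0\circ\Phi^{-t_0}$. The required inclusions follow from the properties of $\sigma_0$ and the invariance of $W$. The statement about the kernel holds because $d\Phi^{-t_0}(0)$ preserves $E_k^+$ and $E_k^-$. ∎

## 4. The degree argument

For a loop $\gamma=(q_j,y_j)_{j=0}^{k-1}\in\Lambda_k$, put
$$a(\gamma)=(q_0,y_{k-1})\in\mathbb R^{2n}.$$

**Proposition 5.** *Assume (H). Let $r\ge2$ and $k$ satisfy (2). Then there are loops $\gamma^0,\dots,\gamma^{r-1}\in D_k^-$ such that*
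$$\sum_i|\mathcal A_k(\gamma^i)|\le\varepsilon,\qquad \sum_i|a(\gamma^i)|^2\ge\frac{r\varepsilon}{\pi}.$$

*Proof.* **Step 1: concatenation.** Identify $(\Lambda_k)^r$ with $\Lambda_{kr}$ by writing the loops $\gamma^0,\dots,\gamma^{r-1}$ one after another. For $\gamma=(\gamma^i)$, put $\mathbf a(\gamma)=(a(\gamma^i))_{i\in\mathbb Z/r}\in\Lambda_r$.

Concatenation changes only the last coupling term of each loop, from $-y^i_{k-1}\cdot q_0^i$ to $-y^i_{k-1}\cdot q_0^{i+1}$. Therefore
$$\mathcal A_{kr}(\gamma)=\sum_i\mathcal A_k(\gamma^i)+P_r(\mathbf a(\gamma)).\tag{4}$$
The same identity holds with $Q$ in place of $\mathcal A$.

Let $F\subset\Lambda_r$ be the positive eigenspace of $P_r$, and let $\Pi$ be the orthogonal projection onto $F$. Then $\dim F=n(r-1)$, and
$$P_r(b)\le P_r(\Pi b)\qquad\text{for all } b\in\Lambda_r.\tag{5}$$
Choose an eigenvector $v\in F$ of the Hessian with eigenvalue $2\sin(\pi/r)$, scaled so that $P_r(v)=\varepsilon$. Then
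$$|v|^2=\frac{\varepsilon}{\sin(\pi/r)}\ge\frac{r\varepsilon}{\pi}.\tag{6}$$

**Step 2: the equation.** On the open set $\Omega=(O_k^-)^r\cap O_{kr}^+\subset\Lambda_{kr}$, define the $C^1$ map
$$G(\gamma)=\Big(\big(\sigma_k^-(\gamma^i)\big)_{i},\ \sigma_{kr}^+(\gamma),\ \Pi\mathbf a(\gamma)\Big)\in(E_k^+)^r\times E_{kr}^-\times F .$$
By (2), the target has dimension
$$r(2nk-\iota_k)+\iota_{kr}+n(r-1)=2nkr=\dim\Omega .$$
Consider the equation
$$G(\gamma)=(0,0,tv),\qquad 0\le t\le1.\tag{7}$$

**Step 3: compactness.** If $\gamma$ solves (7), then $\gamma^i\in W_k^-$ for all $i$, and $\gamma\in W_{kr}^+$. By (3), (4) and (5),
$$|\mathcal A_{kr}(\gamma)|+\sum_i|\mathcal A_k(\gamma^i)|=P_r(\mathbf a(\gamma))\le t^2\varepsilon.\tag{8}$$
Hence $\gamma^i\in D_k^-$ and $\gamma\in D_{kr}^+$. By Lemma 4, the set of all solutions for all $t\in[0,1]$ is exactly
$$X=\{\gamma\in(D_k^-)^r\cap D_{kr}^+:\ \Pi\mathbf a(\gamma)\in[0,1]\,v\}.$$
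This is a compact subset of $\Omega$.

Choose a bounded open set $\Omega'$ with $X\subset\Omega'$ and $\overline{\Omega'}\subset\Omega$. Equation (7) has no solution on $\partial\Omega'$. So the Brouwer degree $\deg(G,\Omega',(0,0,tv))$ is defined and independent of $t$.

**Step 4: the degree is $\pm1$.** For $t=0$, (8) and (3) show that $\gamma=0$ is the only solution.

Let $\xi\in\ker dG(0)$. Then $\xi^i\in E_k^-$ for all $i$, $\xi\in E_{kr}^+$, and $\Pi\mathbf a(\xi)=0$. The quadratic version of (4), together with (5), gives
$$0\le Q_{kr}(\xi)=\sum_iQ_k(\xi^i)+P_r(\mathbf a(\xi))\le\sum_iQ_k(\xi^i).$$
Since $Q_k$ is negative definite on $E_k^-$, we get $\xi=0$. Thus $dG(0)$ is an isomorphism, and the degree is $\pm1$.

It follows that (7) has a solution $\gamma$ for $t=1$. The first inequality of the proposition follows from (8). The second follows from (6), because $|\mathbf a(\gamma)|\ge|\Pi\mathbf a(\gamma)|=|v|$. ∎

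## 5. Proofs of the theorems

*Proof of Theorem A.* Let $N$ be a compact neighbourhood of $0$ containing no periodic orbit of $f$ other than $\{0\}$. We show that $K$ is a hedgehog, that is, $K\ne\{0\}$. This is clear if $K$ meets $\partial N$. Otherwise (H) holds.

Put $\rho_N=\max_N|z|$, and take any $\rho>\max_K|z|$. Let $h=\varepsilon(U)$ be the inner barrier given by Lemma 3 for the open ball $U$ of radius $\rho$ about $0$.

Given $r\ge2$, choose $k$ satisfying (2), and take the loops $\gamma^i$ of Proposition 5. By Lemma 4, the tails ending at these loops have their traces in $N$. So $|a(\gamma^i)|^2\le2\rho_N^2$ for every $i$.

At most $\varepsilon/h$ of these tails have energy greater than $h$. The others have their traces in $U$, by Lemma 3, and so satisfy $|a(\gamma^i)|^2\le2\rho^2$. Consequently
$$\frac{r\varepsilon}{\pi}\le\sum_i|a(\gamma^i)|^2\le2r\rho^2+\frac{2\rho_N^2\,\varepsilon}{h}.$$
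The numbers $\varepsilon$, $h$, $\rho$ and $\rho_N$ depend on neither $r$ nor $k$. Dividing by $r$ and letting $r\to\infty$ gives $\rho^2\ge\varepsilon/(2\pi)$. Since $\rho>\max_K|z|$ was arbitrary,
$$\max_K|z|^2\ge\frac{\varepsilon}{2\pi}>0 .$$
Hence $K\neq\{0\}$. ∎

*Proof of Theorem B.* By the centre manifold theorem [HPS, §5A], there is a $C^2$ submanifold $W^c$ through $x$, tangent to $E^c$, such that $\varphi$ maps a neighbourhood of $x$ in $W^c$ into $W^c$.

The symplectic form restricts to a closed $C^1$ form on $W^c$, non-degenerate near $x$. Moser's proof of Darboux's theorem gives a $C^1$ Darboux chart for it. Indeed, the primitive given by the Poincaré lemma is $C^1$, so Moser's vector field and its flow are $C^1$.

In this chart, $\varphi|_{W^c}$ is a $C^1$ symplectic germ satisfying the hypothesis of Theorem A. Its periodic orbits and hedgehogs are periodic orbits and hedgehogs of $\varphi$. ∎

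*Proof of Corollary C.* Apply Theorem B to the return map on a small transversal to $c$ in the energy level. Then saturate the resulting periodic orbit or hedgehog by the flow. ∎

## 6. Examples

We use a simple criterion. Suppose $\ell$ is continuous and $\ell(\varphi(z))>\ell(z)$ for all $z\ne0$ in a compact neighbourhood $N$ of the fixed point $0$. Then $\operatorname{Inv}(N)=\{0\}$.

To see this, note that $\operatorname{Inv}(N)$ is compact and invariant. A maximum point of $\ell$ on it must be $0$, since otherwise its image has a larger value. A minimum point must also be $0$, since otherwise its preimage has a smaller value. So $\ell$ is constant on $\operatorname{Inv}(N)$, which forces $\operatorname{Inv}(N)=\{0\}$.

*Proof of Proposition D.* (1) For $(q,p)\in\mathbb R^2\times\mathbb R^2$, put
$$H=(q\cdot p)(|q|^2+|p|^2),\qquad \ell=|q|^2-|p|^2 .$$
Along the flow $\dot q=\partial_pH$, $\dot p=-\partial_qH$, we have
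$$\dot\ell=2(|q|^2+|p|^2)^2+8(q\cdot p)^2,$$
which is positive away from $0$. The time-one map $\psi$ is a real-analytic symplectic germ, and $d\psi(0)=\mathrm{id}$ because $H$ is quartic.

Let $B$ be the rotation of $\mathbb R^2$ by $2\pi\theta$, and put $A(q,p)=(Bq,Bp)$. As a map of $\mathbb C^2$, $A$ is unitary with eigenvalues $e^{\pm2\pi i\theta}$. So it is symplectically conjugate to $R_{(\theta,-\theta)}$. It preserves $\ell$. The criterion therefore applies to $\varphi=A\circ\psi$.

(2) On $\mathbb C^2$ consider the vector field
$$\dot z_1=(|z_1|^2+2|z_2|^2)\,z_1,\qquad \dot z_2=-(2|z_1|^2+|z_2|^2)\,z_2 .$$
Its two components contribute $4|z|^2$ and $-4|z|^2$ to the divergence. So its time-one map $\psi$ preserves volume, and $d\psi(0)=\mathrm{id}$.

The function $\ell=|z_1|^2-|z_2|^2$ increases strictly along every non-zero trajectory, and it is preserved by $R_\theta$. The criterion applies to $\varphi=R_\theta\circ\psi$. ∎
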